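\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rems}[lem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\PP}{\mathbb P}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Wc}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{{\operatorname{loc}}}

\title[3D Vlasov-Poisson: fluctuations and Landau diffusion]{Point charges beyond mean field:\\[2mm] Gaussian fluctuations and Landau diffusion\\ around the 3D Vlasov-Poisson equation}
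\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We identify the leading corrections to the mean-field limit for $N$ classical particles in three dimensions with exact Coulomb or gravitational forces, without cutoff or noise, started from independent data. First, the empirical measure satisfies a functional central limit theorem, governed by the linearized Vlasov-Poisson equation. Second, each particle departs from its mean-field characteristic on the larger scale $\sqrt{\log N/N}$, and the rescaled deviation converges to a diffusion whose covariance is Landau's collision matrix, with Coulomb logarithm $\frac12\log N$. Both results hold on the short time interval on which He and Lin recently established the mean-field limit, and their trajectory estimate is our only input on the particle dynamics. The proof uses Liouville's theorem to replace the particle configuration by an independent sample at many successive times, and then compares these samples across dyadic time steps.
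\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\allowdisplaybreaks

\section{Introduction}

\subsection{General overview}
Let $N$ point particles move in $\R^3$ under their mutual Coulomb or gravitational forces, in mean-field scaling. Their states $Z_i=(X_i,V_i)\in\R^6$ solve
\begin{equation}\label{eq:newton}
\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j:j\ne i}K(X_i-X_j),\qquad K(x):=\pm\frac{x}{|x|^3},
\end{equation}
and the initial states are drawn independently from a density $f_\circ$. For large $N$, the empirical measure $\mu_N:=\frac1N\sum_i\delta_{Z_i}$ should follow the Vlasov-Poisson equation
\begin{equation}\label{eq:VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E:=K\ast\rho,\qquad\rho:=\int_{\R^3}f\,dv.
\end{equation}
Kinetic theory makes two predictions about what this approximation leaves out. The empirical measure should fluctuate on the scale $N^{-1/2}$, as a Gaussian field transported by the linearized equation. In addition, binary encounters should make each velocity diffuse, with the matrix computed by Landau~\cite{Landau} and at a rate enhanced by the Coulomb logarithm. We prove both predictions for the exact dynamics~\eqref{eq:newton}, with either sign, on the time interval where the mean-field limit itself is presently known.

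\medskip
The mean-field limit is classical for smooth forces~\cite{BH,Dobrushin}. It was later obtained for mild singularities~\cite{HJ} and for Coulomb forces with an $N$-dependent cutoff, see e.g.~\cite{LP}. The duality method of Bresch, Duerinckx and Jabin~\cite{BDJ} covers all square-integrable forces, and Duerinckx and Jabin~\cite{DJa} combined it with velocity averaging to reach the 2D Coulomb force. Very recently, He and Lin~\cite{HLa,HLb} settled the 3D case for both signs, on a short time interval depending on $f_\circ$. They show that the particles stay within $N^{-1/2+\e}$ of the mean-field characteristics in quadratic mean.

The theory of fluctuations is less advanced. For smooth forces it goes back to~\cite{BH}. The work~\cite{DJa} proves the convergence of finite-dimensional distributions for a class of forces containing the 2D Coulomb force, and leaves tightness in path space open. In~3D, the approximate flow method of~\cite{DJb} treats forces of size $|x|^{-\gamma}$ with $\gamma<9-\sqrt{51}\approx1.86$. That method describes the limit of the likelihood ratio between the $N$-particle law and~$f^{\otimes N}$. The exponent $\gamma=2$ is exactly the threshold at which this limit may become singular, and the deterministic Coulomb case is announced in~\cite{DJb} only around a homogeneous Maxwellian. With a fixed Brownian noise in velocity, a functional central limit theorem for the repulsive 3D system is proved in~\cite{ZW}. To our knowledge, no fluctuation theorem was available for~\eqref{eq:newton} away from equilibrium.

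Landau's diffusion has been derived for a test particle in a prescribed smooth random field~\cite{KP,DGL} and for a tagged particle in a free gas~\cite{BLB}. For interacting particles with smooth forces, the collisional correction to mean field was identified on short time scales in~\cite{DSR}. The Coulomb logarithm is absent from these models. We are not aware of an earlier derivation of it from~\eqref{eq:newton}.

\subsection{Main result 1: fluctuations around mean field}
Throughout, $f_\circ\in C^\infty_c(\R^6)$ is a probability density and $f$ is the corresponding solution of~\eqref{eq:VP}. It is smooth and compactly supported on every interval $[0,T]$, cf.~\cite{Pfaffelmoser}. We write $\Phi_{t,s}$ for the flow of the vector field $(v,E)$, and set
\[\bar Z_i(t)=(\bar X_i,\bar V_i)(t):=\Phi_{t,0}(Z_i(0)),\qquad d_i:=\sup_{[0,T]}\big(|X_i-\bar X_i|+|V_i-\bar V_i|\big).\]
The characteristics $\bar Z_i$ are independent. We work on any interval $[0,T]$ with the following property.
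\begin{enumerate}[(H)]
\item[(H)] \emph{For every $\e>0$, with probability tending to $1$ as $N\uparrow\infty$, the solution of~\eqref{eq:newton} exists without collision on $[0,T]$ and satisfies $\frac1N\sum_id_i^2\le N^{-1+\e}$.}
\end{enumerate}
The following is contained in Theorem~A(i) of~\cite{HLa} in the repulsive case, and in Theorem~A(i) of~\cite{HLb} in the attractive case. We use it as stated, and nothing from its proof.

\begin{theor}[He and Lin]\label{th:HL}
For either sign in~\eqref{eq:newton} and every probability density $f_\circ\in C^\infty_c(\R^6)$, there is an explicit time $T_0=T_0(f_\circ)>0$ such that {\rm(H)} holds for all $T\le T_0$.
\end{theor}

Consider the fluctuation field $\zeta_N(t):=\sqrt N(\mu_N(t)-f_t)$, set to zero if the dynamics breaks down before time $T$. Let $S_t$ be the solution operator of the linearized equation
\begin{equation}\label{eq:lin}
\partial_t\zeta+v\cdot\nabla_x\zeta+E\cdot\nabla_v\zeta+(K\ast\zeta)\cdot\nabla_vf=0,
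\end{equation}
see Section~\ref{sec:lin}. Let $\zeta_\circ$ be the centered Gaussian field on $\R^6$ such that $\langle\zeta_\circ,\varphi\rangle$ has variance $\int\varphi^2f_\circ-(\int\varphi f_\circ)^2$.

\begin{theor}\label{th:clt}
Let $T\le T_0$, or more generally assume {\rm(H)}. For every $\beta>4$ there is $c>0$ such that, with probability tending to $1$,
\[\sup_{0\le t\le T}\|\zeta_N(t)-S_t\zeta_N(0)\|_{H^{-\beta}(\R^6)}\le N^{-c}.\]
In particular, $\zeta_N$ converges in law in $C([0,T];H^{-\beta}(\R^6))$ to the solution $t\mapsto S_t\zeta_\circ$ of~\eqref{eq:lin}.
\end{theor}

\subsection{Main result 2: Landau diffusion}
Encounters leave no trace in the limit~\eqref{eq:lin}, but they dominate the error for each individual particle. Define the Landau matrix
\begin{equation}\label{eq:A}
A(t,x,v):=2\pi\int_{\R^3}\frac{\Pi(v-v_*)}{|v-v_*|}\,f_t(x,v_*)\,dv_*,\qquad\Pi(u):=\operatorname{Id}-\frac{u\otimes u}{|u|^2}.
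\end{equation}
Given a characteristic $\bar Z=(\bar X,\bar V)$ with initial law $f_\circ$ and an independent Brownian motion~$B$ in $\R^3$, let $\Xi=(\xi,\eta)$ solve
\begin{equation}\label{eq:SDE}
d\xi=\eta\,dt,\qquad d\eta=\nabla E(t,\bar X)\,\xi\,dt+A(t,\bar Z)^{1/2}\,dB,\qquad\Xi(0)=0.
\end{equation}

\begin{theor}\label{th:landau}
Let $T\le T_0$, or more generally assume {\rm(H)}.
\begin{enumerate}[(i)]
\item For every $t\in[0,T]$, with probability tending to $1$,
\[\frac1N\sum_{i=1}^N\big|Z_i(t)-\bar Z_i(t)-D_i(t)\big|\le N^{-\frac12}(\log N)^{0.46},\]
where $D_i$ is the following explicit function of the independent characteristics,
\[D_i(t):=\int_0^t\nabla_v\Phi_{t,s}(\bar Z_i(s))\Big(\frac1N\sum_{j:j\ne i}K(\bar X_i-\bar X_j)-E(s,\bar X_i)\Big)ds.\]
\item Suppose also that $T^2\|\nabla E\|_{L^\infty([0,T]\times\R^3)}\le\frac12$. Then, for every $n\ge1$,
\[\Big(\bar Z_i,\sqrt{\tfrac N{\log N}}\,(Z_i-\bar Z_i)\Big)_{1\le i\le n}\]
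converges in finite-dimensional distributions on $[0,T]$ to $n$ independent copies of~$(\bar Z,\Xi)$. Moreover, for every $t\in[0,T]$,
\[\sqrt{\tfrac N{\log N}}\,\frac1N\sum_{i=1}^N|Z_i(t)-\bar Z_i(t)|\to\E|\Xi(t)|\qquad\text{in probability}.\]
\end{enumerate}
\end{theor}

\begin{rems}\
\begin{enumerate}[(a)]
\item \emph{Time of validity:}
The condition in (ii) prevents two characteristics from crossing twice. It holds for $T\le T_0$, since the time of He and Lin satisfies $T_0^2\|\nabla E\|_{L^\infty}\le\frac1{64}$; see~\cite[Lemma~1.2]{HLb}, which does not depend on the sign. We do not extend {\rm(H)} beyond~$T_0$, and the 3D mean-field limit on arbitrary time intervals remains open. Any extension of {\rm(H)} would carry Theorem~\ref{th:clt} and Theorem~\ref{th:landau}(i) with it.

\smallskip\item \emph{The Coulomb logarithm:}
In the present units, Landau's velocity covariance per unit time is $\frac2N(\log\Lambda)A$, where $\Lambda$ is the ratio of the largest to the smallest impact parameter. Our result gives $\log\Lambda=\frac12\log N$. The reason is that the closest encounter of a typical particle occurs at distance $N^{-1/2}$. The textbook value $\log N$ also counts impact parameters down to $N^{-1}$, which only rare particles experience on bounded time intervals. The same reduction is familiar from Moli\`ere's theory of multiple scattering~\cite{Bethe}.

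\smallskip\item \emph{Friction:}
The friction term in Landau's operator is of order $\log N/N$ and is invisible at the scales considered here. We thus derive the diffusion matrix, but not the full collision operator as a correction to~\eqref{eq:VP}.
\end{enumerate}
\end{rems}

\subsection{Resampling approach}
The difficulty sits at distance $N^{-1/2}$. A typical particle has encounters at that distance, and it has left its characteristic by more than that. These encounters therefore cannot be read off the characteristics $\bar Z_i$. Their impulses add up, in absolute value, to at least the size of the fluctuations. Cancellations are needed, and hence some form of independence at positive times. We proceed in three steps.

First, Liouville's theorem and (H) show that the law of the particles at time $s$ has entropy at most $N^{1/2+\e}$ relative to a regularization of $f_s^{\otimes N}$. This is the size that corresponds to the total variation bound on marginals in~\cite[Theorem~A(iii)]{HLa}. By Marton's inequality~\cite{Marton}, the configuration then \emph{coincides} with an independent sample of $f_s$, except for a fraction $N^{-1/4+\e}$ of the particles. During a short time step, the characteristics issued from this sample predict almost all encounters correctly.

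Second, we pass from a time step $h$ to the time step $2h$. Each such comparison involves two samples that are both exactly independent, however they are coupled. It therefore requires no further information on the true dynamics. With polynomially short steps this proves Theorem~\ref{th:clt}. Feeding the result back into the comparison removes the loss $N^\e$ in~(H) and reaches steps of length $(\log N)^{-10/11}$.

Third, for impact parameters above $N^{-1/2}(\log N)^4$, we return to the original characteristics. The displacements of the particles may be correlated with the sample in an arbitrary way, so we estimate the linearized force in cut norm. We use a symmetrization argument of the kind developed for sampling large matrices~\cite{RV}, together with velocity averaging, whose usefulness for mean-field limits was shown in~\cite{DJa}.

\subsection*{Notation}
We fix a small $\e>0$ and set
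\[\ell:=N^{-\frac12},\qquad L:=\log N,\qquad\Theta:=N^\e.\]
We write $\lesssim$ and $\simeq$ for bounds up to constants independent of $N$, which is always large. We write $a\lessapprox b$ for $a\lesssim\Theta^{C}b$ with an absolute constant $C$; this absorbs powers of $L$. A sufficiently small absolute value of $\e$ works everywhere, except in one interpolation where it depends on $\beta$. We let $X_{ij}:=X_i-X_j$ and $\|a\|_q:=(\frac1N\sum_i|a_i|^q)^{1/q}$ for families $a=(a_i)_{1\le i\le N}$. We also set
\[\nu_t:=\mu_N(t)-f_t,\qquad\bar\nu_t:=\frac1N\sum_i\delta_{\bar Z_i(t)}-f_t=(\Phi_{t,0})_\#\nu_0.\]
Let $\chi$ be smooth and radial, with $\one_{|x|\le1}\le\chi\le\one_{|x|\le2}$. For a \emph{scale} $b\in2^{\mathbb Z}$, define
\[K_{<b}:=\chi(\cdot/b)K,\qquad K_{>b}:=K-K_{<b},\qquad K_b:=K_{<b}-K_{<b/2}=b^{-2}K_1(\cdot/b).\]
Sums over $b$ run over scales, and a cutoff such as $\ell$ in $K_{<\ell}$ is rounded to a scale. Since $K$ is odd and $\rho$ is smooth, we have $\|K_{<b}\ast\rho\|_{W^{1,\infty}}\lesssim b^2$.

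\section{Resampling the particle system}

\subsection{Impulses}
Let $\Gc_0$ be the event that the dynamics exists without collision on $[0,T]$ and that $\|d\|_2\le\ell\Theta$. By (H) we have $\PP[\Gc_0]\to1$. On $\Gc_0$, every $d_i$ is at most $\Theta$. Our main object is the impulse received by a particle in excess of the mean field,
\[P_i(t):=\int_0^t\Big(\frac1N\sum_{j:j\ne i}K(X_{ij})-E(s,X_i)\Big)ds.\]
Thus $dV_i=E(t,X_i)dt+dP_i$. All derivatives of $E$ are bounded. Subtracting the equation for $\bar Z_i$ and linearizing it, we get
\begin{equation}\label{eq:duhamel}
|P_i(t)|\lesssim d_i,\qquad Z_i(t)-\bar Z_i(t)=\int_0^t\nabla_v\Phi_{t,s}(\bar Z_i(s))\,dP_i(s)+O(d_i^2).
\end{equation}
For $s\le t$, Gronwall's inequality bounds the difference $(y,w):=Z_i(t)-\Phi_{t,s}(Z_i(s))$ by
\begin{equation}\label{eq:restart}
|y|\lesssim\int_s^t|P_i-P_i(s)|,\qquad|w|\lesssim|P_i(t)-P_i(s)|+\int_s^t|P_i-P_i(s)|.
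\end{equation}

\subsection{Coupling with independent samples}
\begin{lem}\label{lem:coupling}
For every $s\in[0,T]$ there is a random vector $(Z^s_j)_{1\le j\le N}$ with law $f_s^{\otimes N}$, defined on an extension of the probability space, such that the set $\Ec_s:=\{j:Z_j^s\ne Z_j(s)\}$ satisfies
\[\E\big[\one_{\Gc_0}\,\sharp\Ec_s\big]\lesssim Np,\qquad p:=N^{-\frac14}\Theta.\]
\end{lem}

\begin{proof}
Let $g:=(1-\ell)f_s+\ell M$, where $M$ is the probability density proportional to $\exp(-\sqrt{1+|z|^2})$. As $g$ is nonnegative with bounded second derivatives, we have $|\nabla g|^2\lesssim g$. Moreover, $g\gtrsim\ell$ on $\supp f_s$ and $g=\ell M$ elsewhere. Hence
\[\|\nabla^2\log g\|_{L^\infty}\lesssim\ell^{-1},\qquad\int|\nabla\log g|^2f_s\lesssim\int_{\supp f_s}\frac{f_s}g\lesssim1.\]
Let $\pi$ be the law of $(Z_j(s))_j$ conditioned on $\Gc_0$. On collision-free trajectories, the flow of~\eqref{eq:newton} is injective and preserves volume. Since $f_\circ(Z_j(0))=f_s(\bar Z_j(s))$, the density of $\pi$ at the point $(Z_j(s))_j$ is $\PP[\Gc_0]^{-1}\prod_jf_s(\bar Z_j(s))$. Using $f_s\le(1-\ell)^{-1}g$, Taylor's formula and the Cauchy-Schwarz inequality, we bound the relative entropy by
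\[\Ent(\pi|g^{\otimes N})\lesssim1+N\ell+\E\Big[\sum_j\big(|\nabla\log g(\bar Z_j(s))|\,d_j+\ell^{-1}d_j^2\big)\,\Big|\,\Gc_0\Big]\lesssim N^{\frac12}\Theta^2.\]
Marton's inequality~\cite{Marton} provides a coupling of $\pi$ with the product measure $g^{\otimes N}$ for which the expected number of distinct coordinates is at most $(\frac N2\Ent(\pi|g^{\otimes N}))^{1/2}\lesssim Np$. We then couple $g^{\otimes N}$ with $f_s^{\otimes N}$ coordinate by coordinate, which changes at most $N\ell$ coordinates on average. This defines $Z^s$ on $\Gc_0$. On the complement, we draw it independently from $f_s^{\otimes N}$.
\end{proof}

We now fix a scale $r\simeq N^{-3/10}$ and a number $h_0\simeq N^{-1/100}$ of the form $2^{-k}T$. Note that
\begin{equation}\label{eq:param}
pr\lesssim\ell N^{-\frac1{20}}\Theta,\qquad r^2\lesssim\ell N^{-\frac1{10}},\qquad Nr^3\simeq N^{\frac1{10}}.
\end{equation}
A \emph{time step} is a number $h=2^{-k}T\ge h_0$ with $k\in\N$. A \emph{window} is an interval $[s,s+h]\subset[0,T]$ with $s\in h\N$.

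We apply Lemma~\ref{lem:coupling} for each $s\in h_0\N\cap(0,T]$, and extend the result to all times by setting $Z_j^s(t)=(X_j^s,V_j^s)(t):=\Phi_{t,s}(Z^s_j)$. For $s=0$ we take $Z^0:=\bar Z$ and $\Ec_0:=\varnothing$. We call $Z^s$ a \emph{sample}. Each sample consists of $N$ independent characteristics with law $f$. We never use any property of the joint law of two samples other than Lemma~\ref{lem:coupling}.

\section{Estimates for independent samples}

\subsection{Occupation times}
For two characteristics $\gamma,\gamma'$ with relative position $x(t)$ and relative velocity $u(t)$, and for an interval $J\subset[0,T]$, define
\[o_J^b:=\big|\{t\in J:|x(t)|\le4b\}\big|,\qquad W_J^b(\gamma,\gamma'):=\frac{o_J^b}{Nb^3}.\]

\begin{lem}\label{lem:occ}
For any $t\in[0,T]$ such that $|x(t)|\le4b$, we have
\begin{equation}\label{eq:occ}
o^b_{[0,T]}\lesssim b/|u(t)|.
\end{equation}
If $\gamma$ is fixed and $\gamma'$ has law $f$, then, uniformly in $\gamma$, for $b\le b'$ and $q>0$,
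\begin{gather*}
\E[o_J^b]\lesssim|J|b^3,\qquad\E\big[o_J^b\one_{o_J^b>b/q}\big]\lesssim|J|b^3q^3,\\
\E[o_J^bo_J^{b'}]\lesssim|J|b^3b',\qquad\E[(o_J^b)^3]\lesssim|J|b^5.
\end{gather*}
\end{lem}

\begin{proof}
Set $q_0:=|u(t)|$. Since $o^b_{[0,T]}\le T$, we may assume that $q_0/b$ exceeds a large constant. The flow is bi-Lipschitz, so $|x|+|u|\simeq q_0$ and $|\ddot x|\lesssim q_0$ on $[0,T]$. At any time~$t_1$ with $|x(t_1)|\le4b$ we thus have $|u(t_1)|\gtrsim q_0$. It follows that $|x(t')|\ge cq_0|t'-t_1|-4b$ for $|t'-t_1|\le c$, with $c>0$ fixed. Covering $[0,T]$ by intervals of length $c$ gives~\eqref{eq:occ}.

For the moments, write one factor as $o_J^b=\int_J\one_{|x(t)|\le4b}\,dt$, and bound the other factors and the indicator by~\eqref{eq:occ}. The pair $(x(t),u(t))$ has a bounded density, with $u(t)$ confined to a ball of fixed radius. It remains to integrate $1$, $\one_{|u|\le Cq}$, $|u|^{-1}$ and $|u|^{-2}$ over that ball.
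\end{proof}

\subsection{Fluctuating fields}
For a kernel $k$, the centered field of the sample $Z^s$ is
\[G_i^s[k](t):=\frac1N\sum_{j:j\ne i}\big(k(X^s_{ij}(t))-k\ast\rho_t(X_i^s(t))\big).\]
The samples stay in a fixed compact set, so $G_i^s[K_b]=0$ for large $b$. In particular, for $a\ge N^{-1}$, the kernel $K_{>a}$ may be treated as a sum of $O(L)$ pieces $K_b$.

\begin{lem}\label{lem:fields}
The following estimates hold for every sample.
\begin{enumerate}[(i)]
\item For all $t$ and $b$, we have $\E|G_i^s[K_{<b}](t)|\lesssim b$.
\item Let $k$ be a sum of $n$ distinct pieces $K_b$, and let $|\psi|\le1$ depend only on $t$ and $Z_i^s$. Then, for every interval $J$, we have $\E|\int_J\psi\,G_i^s[k]|^2\lesssim n\ell^2|J|$.
\item If all these pieces have $b\ge N^{-1}$, then $\E\sup_J|\int_JG_i^s[k]|^2\lessapprox\ell^2$.
\item If $|k(x)|\le|x|^{-2}\one_{|x|\le2b}$ and $\psi:\R^6\to\mathbb C$ is bounded by $1$, then for all $t$,
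\[\E\Big|\frac1N\sum_i\psi(Z_i^s(t))\,G_i^s[k](t)\Big|\lesssim\ell b+N^{-\frac23}.\]
\end{enumerate}
\end{lem}

\begin{proof}
Item (i) follows from $\|K_{<b}\|_{L^1}\lesssim b$. In (ii), the terms are independent and centered conditionally on $Z_i^s$. By Lemma~\ref{lem:occ}, the variance is at most
\[\frac CN\,\E\Big(\sum_bb^{-2}o_J^b\Big)^2\lesssim\ell^2|J|\sum_{b\le b'}\frac b{b'}\lesssim n\ell^2|J|.\]
For (iii), decompose $J$ into dyadic intervals, with at most two in each generation. By (ii), the expected sum of the squared integrals over a whole generation is $O(L\ell^2)$. As $|G_i^s[k]|\lesssim N^2$, the intervals shorter than $N^{-3}$ contribute $O(N^{-1})$ in total. Only $O(L)$ generations remain.

For (iv), the part of $k$ supported in $|x|\le N^{-2/3}$ contributes $O(N^{-2/3})$ in absolute value. The other part gives a $U$-statistic whose kernel is centered in the second variable. Its projection on that variable is $O(b)$ and contributes $O(\ell b)$. The degenerate remainder has a kernel of $L^2$ norm $O(N^{1/3})$ and contributes $O(N^{-2/3})$ by orthogonality. A similar estimate is noted in~\cite[Section~1.4]{DJb}.
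\end{proof}

\subsection{The good event}
\begin{lem}\label{lem:good}
There is an event $\Gc\subset\Gc_0$ with $\PP[\Gc]\to1$ on which the following hold.
\begin{enumerate}[(i)]
\item For every sample, every window $J$, all $N^{-1}\le b\le1$ and $N^{-2}\le\kappa\le N^2$, and every characteristic $\gamma$ with $|\gamma(0)|\le N$,
\begin{equation}\label{eq:uniform}
\sum_j\kappa\wedge W_J^b(Z_j^s,\gamma)\lesssim|J|+\kappa L.
\end{equation}
\item For all $t\in[0,T]$, $x\in\R^3$ and $b\ge r$, we have $\sharp\{j:|\bar X_j(t)-x|\le4b\}\lesssim Nb^3$.
\item We have $\|\nu_0\|_{H^{-4}}\le\ell\Theta$, and for all $t\in[0,T]$,
\begin{equation}\label{eq:weak}
|\langle\nu_t,\varphi\rangle|+|\langle\bar\nu_t,\varphi\rangle|\lesssim\ell\Theta\|\varphi\|_{C^4_b}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
A sum of independent variables in $[0,\kappa]$ with total mean $m$ exceeds $2m+\lambda\kappa$ with probability at most $e^{-\lambda}$. In (i) we have $m\lesssim|J|$ by Lemma~\ref{lem:occ}. Take $\lambda=100L$ and a union bound over samples, windows, dyadic values of $b$ and $\kappa$, and initial points $\gamma(0)$ in an $N^{-2}$-net. Replacing $\gamma$ by a point of the net is compensated by doubling $b$. Item (ii) is proved in the same way, since $Nr^3\gg L$.

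For (iii), Dirac masses are bounded in $H^{-4}(\R^6)$, so $\E\|\nu_0\|_{H^{-4}}^2\lesssim\ell^2$. The bound on $\bar\nu_t$ follows because $\nu_0$ is supported in a fixed compact set. Finally, $|\langle\nu_t-\bar\nu_t,\varphi\rangle|\le\|\nabla\varphi\|_{L^\infty}\|d\|_1$.
\end{proof}

From now on, we measure random families $a=(a_i)_{1\le i\le N}$ by
\[\M[a]:=\E\big[\one_\Gc\|a\|_1\big].\]
Inside $\M$, the letter $i$ always denotes the averaged index. For instance, $\M[\one_{\Ec_s}]\lesssim p$, and
\begin{equation}\label{eq:tail}
\M[d\,\one_{d>\lambda}]\le\ell^2\Theta^2\lambda^{-1}\qquad\text{for all $\lambda>0$}.
\end{equation}

\subsection{Comparison of two samples}
For arbitrary random weights $e_i\in[0,\infty]$ and a window $J$, set
\[Q_J^b[e]:=\max_s\,\M\Big[(e_i\wedge b)\sum_{j:j\ne i}W_J^b(Z_i^s,Z_j^s)\Big].\]
This quantity controls differences of forces. Indeed,
\begin{equation}\label{eq:secant}
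|K_b(x)-K_b(x')|\lesssim b^{-3}\big(|x-x'|\wedge b\big)\big(\one_{|x|\le2b}+\one_{|x'|\le2b}\big),
\end{equation}
and $W_J^b$ is symmetric. So, whenever $\sup_J|X_i^s-X_i^{s'}|\le e_i$ for all $i$,
\begin{equation}\label{eq:compare}
\M\Big[\frac1N\sum_{j:j\ne i}\int_J\big|K_b(X_{ij}^s)-K_b(X_{ij}^{s'})\big|\Big]\lesssim Q_J^b[e].
\end{equation}

\begin{lem}\label{lem:Q}
Let $J$ be a window of length $h$, and let $N^{-1}\le a\le r$. Then
\begin{align}
Q_J^b[e]&\lesssim\big(h+L\ell^2a^{-\frac12}b^{-\frac32}\big)\M[e\wedge b]+ha^{\frac32}b^{-\frac12}\qquad\text{for $a\le b\le r$},\label{eq:Q1}\\
\sum_{b\le r}Q_J^b[e]&\lesssim L\big(h+\ell^2a^{-2}\big)\M[e\wedge r]+ha.\label{eq:Q2}
\end{align}
If $e_i\lesssim hd_i$ outside a random set $\Ec$ with $\M[\one_\Ec]\lesssim p$, then
\begin{equation}\label{eq:Q3}
\sum_{b\le r}Q_J^b[e]\lessapprox\ell h^{\frac54}.
\end{equation}
\end{lem}

\begin{proof}
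Let $\kappa:=\ell^2a^{-1/2}b^{-3/2}$. By~\eqref{eq:uniform}, the pairs with $W_J^b\le\kappa$ give the first term in~\eqref{eq:Q1}. The inequality $W_J^b>\kappa$ means $o_J^b>b/q$ with $q=(a/b)^{1/2}$. By Lemma~\ref{lem:occ}, those pairs contribute $O(hbq^3)$, which is the second term.

If $e$ is bounded by a constant $e_*\in(0,\infty]$, the first moment in Lemma~\ref{lem:occ} gives
\begin{equation}\label{eq:Q0}
Q_J^b[e]\lesssim h(b\wedge e_*).
\end{equation}
Using this with $e_*=\infty$ for $b<a$, and~\eqref{eq:Q1} for $b\ge a$, we get~\eqref{eq:Q2}.

For~\eqref{eq:Q3}, take $a=e_*:=\ell h^{1/4}$. By~\eqref{eq:Q0}, the weights $e\one_{e\le e_*}$ contribute $O(Lhe_*)$. By~\eqref{eq:tail} and~\eqref{eq:param}, the other weights satisfy
\[\M[(e\wedge r)\one_{e>e_*}]\lesssim h^2\ell^2\Theta^2e_*^{-1}+pr\lessapprox\ell h^{\frac74}.\]
We conclude by~\eqref{eq:Q2}, as $\ell^2a^{-2}=h^{-1/2}$.
\end{proof}

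\subsection{Cancellations in the linearized force}
The previous lemma takes absolute values. The next one retains the cancellations in $\nabla K_b$, for displacements that may depend on the sample in any way.

\begin{lem}\label{lem:cut}
Let $b\le1$, $\delta>0$ and $[s,t]\subset[0,T]$ be deterministic. Let $\Sc$ be a random set of labels, and let $(\xi_j)_{j\in\Sc}$ be random Lipschitz curves with $|\xi_j|+|\dot\xi_j|\le\delta$ on $[s,t]$. Then
\[\M\Big[\one_{i\in\Sc}\frac1N\sum_{j\in\Sc\setminus\{i\}}\int_s^t\nabla K_b(\bar X_{ij})(\xi_i-\xi_j)\Big]\lesssim\delta\Big(b^{\frac14}+\frac\ell b\Big).\]
\end{lem}

\begin{proof}
Let $k$ be an entry of the matrix $\nabla K_b$. For an interval $I$, let $m(z,z'):=\int_Ik(x(t'))dt'$, where $x$ is the relative position of the characteristics issued from $z$ and $z'$. With $z_i:=Z_i(0)$, define
\[\mathfrak c_I:=N^{-2}\sup_{|\alpha_i|,|\alpha'_j|\le1}\Big|\sum_{i\ne j}\alpha_i\alpha_j'\,m(z_i,z_j)\Big|.\]
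Write $\xi_j(t')=\xi_j(s)+\int_s^{t'}\dot\xi_j$. The $\|\cdot\|_1$ norm of the family in the statement is then at most $C\delta(\mathfrak c_{[s,t]}+\int_s^t\mathfrak c_{[t',t]}dt')$, summed over the entries $k$. It suffices to prove $\E[\mathfrak c_I]\lesssim b^{1/4}+\ell/b$, which we do in two steps.

\medskip\noindent
{\bf Step~1:} Proof that
\begin{equation}\label{eq:sampling}
\E[\mathfrak c_I]\lesssim\|m\|_\square+\ell\|m\|_{L^2(f_\circ^{\otimes2})},\qquad\|m\|_\square:=\sup_{|g|,|g'|\le1}\Big|\iint m\,(gf_\circ)\otimes(g'f_\circ)\Big|.
\end{equation}
A sum over $i\ne j$ is four times the average, over all sets $U$ of labels, of the sum over $i\in U$ and $j\notin U$. We may thus fix $U$ and restrict to these indices. For any class $\mathcal H$ of functions, symmetrization and the contraction principle~\cite[Theorem~4.12]{LT} give
\begin{equation}\label{eq:contraction}
\E\sup_{g\in\mathcal H}\sum_{i\in U}|g(z_i)|\le N\sup_{g\in\mathcal H}\|g\|_{L^1(f_\circ)}+4\,\E\sup_{g\in\mathcal H}\Big|\sum_{i\in U}\epsilon_ig(z_i)\Big|,
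\end{equation}
with independent random signs $\epsilon_i$. We apply this conditionally on $(z_j)_{j\notin U}$, to the functions $g=\sum_{j\notin U}\alpha_j'm(\cdot,z_j)$. The last supremum equals $\sum_{j\notin U}|\sum_{i\in U}\epsilon_im(z_i,z_j)|$, which has mean at most $N^{3/2}\|m\|_{L^2}$. By duality, the first term on the right equals
\[N\sup_{|g|\le1}\sum_{j\notin U}\Big|\int g(z)m(z,z_j)f_\circ(z)\,dz\Big|.\]
A second application of~\eqref{eq:contraction}, now in the variables $(z_j)_{j\notin U}$, bounds its mean by
\[N^2\|m\|_\square+4N\,\E\Big\|\sum_{j\notin U}\epsilon_jm(\cdot,z_j)\Big\|_{L^1(f_\circ)}\le N^2\|m\|_\square+4N^{\frac32}\|m\|_{L^2}.\]
This proves~\eqref{eq:sampling}.

\medskip\noindent
{\bf Step~2:} Norms of $m$.\\
Since $|m|\lesssim b^{-3}o_I^b$, Lemma~\ref{lem:occ} gives $\|m\|_{L^2}\lesssim b^{-1}$. For $|g|\le1$, the function $\tilde g_t:=(gf_\circ)\circ\Phi_{0,t}$ is bounded and compactly supported, and it solves $\partial_t\tilde g+v\cdot\nabla_x\tilde g=-\operatorname{div}_v(E\tilde g)$. By the averaging lemma~\cite{DL}, in the form of~\cite[Lemma~4.1]{DJa}, its velocity average $\rho_g:=\int\tilde g\,dv$ is bounded in $L^2(0,T;H^{1/4}(\R^3))$, uniformly in $g$. The kernel $k$ has mean zero, has bounded $L^1$ norm, and is supported in $|x|\le2b$. Its Fourier transform therefore satisfies $|\hat k(\omega)|\lesssim1\wedge(b|\omega|)\le(b|\omega|)^{1/4}$. Hence
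\[\Big|\iint m\,(gf_\circ)\otimes(g'f_\circ)\Big|=\Big|\int_I\int_{\R^3}\rho_g\,(k\ast\rho_{g'})\Big|\lesssim b^{\frac14}.\qedhere\]
\end{proof}

\section{Approximation of the force by independent samples}

For a time step $h$, we define the field resampled at the beginning of each window by
\[G_i^{(h)}[k](t):=G_i^s[k](t)\qquad\text{for $t\in[s,s+h)$, $s\in h\N$}.\]
For kernels of range at most $r$, the centering terms are $O(r^2)$, which is always negligible by~\eqref{eq:param}.

\subsection{Doubling the time step}
Define
\begin{align*}
\alpha(h)&:=\M\Big[\int_0^T\big|G^{(h)}[K_{<r}]-G^{(2h)}[K_{<r}]\big|\Big],\\
\omega(h)&:=\sup_{0\le\theta\le h}\ \sum_{s\in h\N\cap[0,T)}\M[P(s+\theta)-P(s)].
\end{align*}

\begin{lem}\label{lem:double}
For every time step $h\le T/2$ and every $N^{-1}\le a\le r$,
\begin{align}
\alpha(h)&\lessapprox\ell h^{\frac14},\label{eq:alpha1}\\
\alpha(h)&\lesssim L\big(h+\ell^2a^{-2}\big)\big(h\,\omega(h)+pr/h\big)+a+r^2.\label{eq:alpha2}
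\end{align}
\end{lem}

\begin{proof}
Let $s\in2h\N$. The two fields agree on $[s,s+h)$. On $J:=[s+h,s+2h]$ they are built from $Z^{s+h}$ and $Z^s$. Set $e_i:=\sup_J|X_i^{s+h}-X_i^s|$. For $i\notin\Ec_s\cup\Ec_{s+h}$, these two characteristics pass through $Z_i(s+h)$ and $Z_i(s)$, respectively. Then~\eqref{eq:restart} gives
\[e_i\lesssim\int_s^{s+h}|P_i-P_i(s)|+h|P_i(s+h)-P_i(s)|\lesssim hd_i.\]
We apply~\eqref{eq:compare} and sum over $b$ and $s$. The first estimate follows from~\eqref{eq:Q3} and the second from~\eqref{eq:Q2}.
\end{proof}

\subsection{The shortest time step}
The next lemma is the only place where the true short-range force is estimated.

\begin{lem}\label{lem:finest}
There is a random set $\Wc$ of labels with $\M[\one_\Wc]\lessapprox h_0^{1/2}$ such that $d_i\le r$ for $i\notin\Wc$ and
\[\M\Big[\one_{i\notin\Wc}\int_0^T\Big|\frac1N\sum_{j:j\ne i}K_{<r}(X_{ij})-G_i^{(h_0)}[K_{<r}]\Big|\Big]\lessapprox\ell h_0^{\frac14}.\]
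\end{lem}

\begin{proof}
We work on $\Gc$, and write $h:=h_0$ and $e_*:=\ell h^{1/4}$. Fix a window $J=[s,s+h]$. Let $\gamma_j$ be the characteristic through $Z_j(s)$, and let $Y_j$ be its position. Thus $\gamma_j=Z_j^s$ for $j\notin\Ec_s$. For all $j$ we have $|\gamma_j|\lesssim\Theta$, and by~\eqref{eq:restart},
\[\sup_J|X_j-Y_j|\le e_j:=C_1hd_j\]
for some constant $C_1\ge1$. We put the label $i$ in $\Wc$ if, for some window $J$ of length $h$, one of the following holds:
\begin{enumerate}[(a)]
\item $i\in\Ec_s$ or $e_i>e_*$;
\item $\min_J|X_i^s-Y_j|\le8(e_*\vee e_j)$ for some $j\ne i$;
\item $W_J^b(Z_i^s,\gamma_j)>1$ for some $j\in\Ec_s$ and some scale $b\in[e_*,r]$.
\end{enumerate}
For $i\notin\Wc$, we have $d_i\le\ell h^{-3/4}\le r$. We split the rest of the proof into two steps.

\medskip\noindent
{\bf Step~1:} Size of $\Wc$.\\
We show that each window contributes a mean fraction $\lessapprox h^{3/2}$ of the labels. For~(a), this fraction is $\lesssim p+h^2\ell^2\Theta^2e_*^{-2}\lessapprox h^{3/2}$. For~(c), it is $\lesssim pL^2$ by~\eqref{eq:uniform} with $\kappa=1$.

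For (b), suppose that two characteristics with speed $O(\Theta)$ come within distance $b\lesssim h\Theta$ during $J$. Then $o_J^b\gtrsim b/\Theta$, that is, $W_J^b\gtrsim(\Theta Nb^2)^{-1}$. If $j$ does not satisfy (a), then~(b) requires two members of the sample to come within distance $8e_*$. By Lemma~\ref{lem:occ}, this concerns a mean fraction $\lesssim\Theta Ne_*^2h=\Theta h^{3/2}$ of the labels. If $j$ satisfies (a), we apply~\eqref{eq:uniform} with $b=8(e_*\vee e_j)$ and $\kappa=(\Theta Nb^2)^{-1}$. It shows that $j$ is responsible for at most $C\Theta Nh(e_*^2+e_j^2)+CL$ labels. Summing over these $j$ and dividing by $N$, we again find a mean fraction $\lessapprox h^{3/2}$.

\medskip\noindent
{\bf Step~2:} Force on a particle $i\notin\Wc$.\\
Since (a) and (b) fail, we have on $J$, for all $j\ne i$,
\[|X_{ij}-(X_i^s-Y_j)|\le e_i+e_j\le\tfrac14|X_i^s-Y_j|.\]
In particular, $K_b(X_{ij})\ne0$ implies $|X_i^s-Y_j|\le4b$ and $b\ge e_*$. For $j\notin\Ec_s$, we deduce
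\[|K_b(X_{ij})-K_b(X_{ij}^s)|\lesssim b^{-3}(e_i\wedge b+e_j\wedge b)\one_{|X_{ij}^s|\le4b}.\]
For $j\in\Ec_s$, the term $|K_b(X^s_{ij})|$ satisfies the same bound if $e_j$ is replaced by $\infty$. By~\eqref{eq:Q3}, all these terms contribute $\lessapprox\ell h^{5/4}$ in the window.

There remains the true force exerted by a particle $j\in\Ec_s$. Since (c) fails, \eqref{eq:uniform} gives
\[\sum_{i\notin\Wc}\frac1N\int_J|K_{<r}(X_{ij})|\lesssim\sum_{e_*\le b\le r}b\sum_i1\wedge W_J^b(Z_i^s,\gamma_j)\lesssim rL.\]
These forces contribute $\lesssim prL\lessapprox\ell h^{5/4}$. Summing over the windows concludes the proof.
\end{proof}

\subsection{All scales together}
\begin{prop}\label{prop:meso}
Fix $0<\sigma\le10^{-4}$. Let $h\simeq N^{-\sigma}$ be a time step, let $r_0\simeq h^2$ be a scale, and set $F_t:=K_{>r_0}\ast\nu_t$. Then
\[P_i(t)=\int_0^t\Big(G_i^{(h)}[K_{<r}]+G_i^0[K_{<r_0}-K_{<r}]+F_s(\bar X_i)\Big)ds+\Err_i(t),\]
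where
\[\E\Big[\one_\Gc\sup_{0\le t\le T}\|\Err(t)\|_1\Big]\lessapprox\ell h^{\frac18}.\]
\end{prop}

\begin{proof}
By~\eqref{eq:weak}, we have on $\Gc$, for each $n\ge0$,
\begin{equation}\label{eq:F}
\|F_t\|_{C_b^n}\lesssim\ell\Theta r_0^{-6-n}.
\end{equation}
We split the proof into three steps.

\medskip\noindent
{\bf Step~1:} Labels in $\Wc$.\\
We bound each term separately, noting that $h_0\lesssim h^{100}$. By~\eqref{eq:duhamel} and the Cauchy-Schwarz inequality, $P$ contributes $\lessapprox\ell h_0^{1/4}$. By~\eqref{eq:F}, the field $F$ contributes $\lessapprox\ell h^{-12}h_0^{1/2}$. In the sample fields, the scales $b\le\ell h$ contribute $O(\ell h)$ by Lemma~\ref{lem:fields}(i). The other scales contribute $\lessapprox\ell h^{-1}h_0^{1/4}$, by the Cauchy-Schwarz inequality and Lemma~\ref{lem:fields}(iii) in each window. All of these are $\lessapprox\ell h$.

\medskip\noindent
{\bf Step~2:} Labels outside $\Wc$: short and long scales.\\
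Decompose $K=K_{<r}+(K_{<r_0}-K_{<r})+K_{>r_0}$ in the definition of $P_i$, both in the sum and in~$E$. For the first part, we use Lemma~\ref{lem:finest} and then~\eqref{eq:alpha1} for all time steps between $h_0$ and~$h$. This replaces it by $G_i^{(h)}[K_{<r}]$, with an error $\lessapprox\ell h^{1/4}$. The third part equals $F_s(X_i)$. By~\eqref{eq:F}, it differs from $F_s(\bar X_i)$ by $O(\ell\Theta r_0^{-7}d_i)$. In the second part, the mean field can be evaluated at $\bar X_i$ instead of $X_i$, with an error $O(r_0^2d_i)$. Multiplying it by $\frac{N-1}N$ costs $O(N^{-1})$.

\medskip\noindent
{\bf Step~3:} Labels outside $\Wc$: intermediate scales.\\
For each of the $O(L)$ scales $r<b\le r_0$, it remains to estimate
\[\frac1N\sum_{j:j\ne i}\int_0^t\big(K_b(X_{ij})-K_b(\bar X_{ij})\big).\]
Let $\delta:=\ell h^{-1/4}$ and $\Sc:=\{j:d_j\le\delta\}$. Consider first the pairs with $d_i\vee d_j>\delta$. We use~\eqref{eq:secant} and assign the pair to the particle with the larger deviation. Since $d_i\le r$, the other particle is within distance $b$ of its characteristic. By Lemma~\ref{lem:good}(ii), at any time, each particle is thus assigned $O(Nb^3)$ nonzero terms. These pairs contribute $\lesssim\|d\one_{d>\delta}\|_1\lessapprox\ell h^{1/4}$, uniformly in $t$.

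For $i,j\in\Sc$, we expand around $\bar X_{ij}$ in the displacements $\xi_j:=X_j-\bar X_j$. The quadratic remainder contributes $O(\delta^2/b)$, which is $O(\ell h^{1/4})$. For fixed $t$, Lemma~\ref{lem:cut} bounds the linear term by $C\delta(r_0^{1/4}+\ell/r)\lesssim\ell h^{1/4}$. By Lemma~\ref{lem:good}(ii), this term is Lipschitz in $t$ for the norm~$\|\cdot\|_1$, with constant $\lesssim\|d\|_1\le\ell\Theta$. Using a grid of $O(h^{-1/8})$ times, we find that its supremum in $t$ has expectation $\lessapprox\ell h^{1/8}$ on $\Gc$.
\end{proof}

\section{Fluctuations around mean field}

\subsection{The linearized flow}\label{sec:lin}
Fix $\chi_0\in C_c^\infty(\R^6)$ equal to $1$ within distance $1$ of $\supp f_t$ for all $t\le T$. Define an operator $\Bc_s$ through its adjoint,
\begin{align*}
\Bc_s^*\varphi(z)&:=\chi_0(z)\int K(x_*-x)\cdot\nabla_v\varphi(z_*)f_s(z_*)\,dz_*\\
&\phantom{:}=-\chi_0(z)\int K(x_*-x)\cdot\nabla_vf_s(z_*)\,\varphi(z_*)\,dz_*.
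\end{align*}
Since $K\in L^1_\loc$, the operator $\Bc_s^*$ is bounded on $L^\infty$ and on $H^\beta$ for every $\beta\ge0$. Since $K\in L^{4/3}_\loc$, Young's inequality also gives
\begin{equation}\label{eq:young}
\|\Bc_s^*\varphi\|_{L^2}\lesssim\|\varphi\|_{L^{4/3}}.
\end{equation}
The flow $\Phi$ preserves volume and has bounded derivatives. Hence the Volterra equation
\begin{equation}\label{eq:S}
S_t\nu=(\Phi_{t,0})_\#\nu+\int_0^t(\Phi_{t,s})_\#\Bc_sS_s\nu\,ds
\end{equation}
defines a strongly continuous family of bounded operators on each $H^{-\beta}$, and $S_t^*$ is also bounded on $L^\infty$. If $\nu$ is supported in $\supp f_\circ$, then $S_t\nu$ is supported in $\supp f_t$. The cutoff $\chi_0$ then plays no role, and~\eqref{eq:S} is the mild form of~\eqref{eq:lin}.

\subsection{Proof of Theorem~\ref{th:clt}}
The main point is to prove that
\begin{equation}\label{eq:clt}
\E\Big[\one_\Gc\sup_{0\le t\le T}\|\nu_t-S_t\nu_0\|_{H^{-12}}\Big]\lesssim\ell N^{-10^{-5}}.
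\end{equation}
We use Proposition~\ref{prop:meso} with $\sigma=10^{-4}$. Given $t\le T$ and $\|\varphi\|_{H^{12}}\le1$, the functions $\psi_s:=\nabla_v(\varphi\circ\Phi_{t,s})$ are bounded in $C_b^7$. We call a term \emph{negligible} if its supremum over $t$ and $\varphi$ has expectation $\lessapprox\ell h^{1/8}$ on $\Gc$. By~\eqref{eq:duhamel}, Taylor's formula and the chain rule,
\[\langle\nu_t-\bar\nu_t,\varphi\rangle=\frac1N\sum_i\int_0^t\psi_s(\bar Z_i(s))\cdot dP_i(s)+O(\ell^2\Theta^2).\]
We insert the decomposition of $P_i$. The contribution of $\Err$ is negligible after an integration by parts in time. We treat the other terms and conclude in three steps.

\medskip\noindent
{\bf Step~1:} The sample fields are negligible.\\
Let $J$ be a window of length $h$ starting at $s_0$. In the term containing $G^{(h)}$, we first replace $\psi_s(\bar Z_i)$ by $\psi_s(Z_i^{s_0})$. The difference is $O(\lambda_i)$, where $\lambda_i:=1\wedge d_i$ for $i\notin\Ec_{s_0}$ and $\lambda_i:=1$ otherwise. The error in the window is at most $C\sum_{b\le r}Q_J^b[r\lambda]+Chr^2$. As $r\le h$, this is $\lessapprox\ell h^{5/4}$ by~\eqref{eq:Q3}.

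Both sample fields are now tested against a function of their own sample. Expand $\chi_0\psi_s$ in Fourier series on a large cube. The coefficients are $O((1+|n|)^{-7})$, $n\in\mathbb Z^6$, uniformly in $s,t,\varphi$. We apply Lemma~\ref{lem:fields}(iv) to each Fourier mode and integrate in time. This gives $O(\ell r_0+N^{-2/3})$, which is negligible.

\medskip\noindent
{\bf Step~2:} The long-range field.\\
We write
\[\frac1N\sum_i\psi_s(\bar Z_i)\cdot F_s(\bar X_i)=\langle f_s,\psi_s\cdot K\ast\nu_s\rangle-\langle f_s,\psi_s\cdot K_{<r_0}\ast\nu_s\rangle+\langle\bar\nu_s,\psi_s\cdot F_s\rangle.\]
By~\eqref{eq:weak} and~\eqref{eq:F}, the last term is $\lessapprox\ell^2r_0^{-10}$. The middle term is the pairing of $\nu_s$ with a function of $C^4_b$ norm $O(r_0)$, so it is $\lessapprox\ell r_0$. Finally, $\langle\mu_N,|1-\chi_0|\rangle\lesssim\|d\|_2^2$, so the first term equals $\langle\Bc_s\nu_s,\varphi\circ\Phi_{t,s}\rangle+O(\ell^2\Theta^2)$.

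\medskip\noindent
{\bf Step~3:} Conclusion.\\
We have shown that $\nu_t$ satisfies~\eqref{eq:S} up to a remainder whose norm in $C([0,T];H^{-12})$ has expectation $\lessapprox\ell h^{1/8}$ on $\Gc$. Gronwall's inequality gives~\eqref{eq:clt}, provided $\e$ is small enough.

Now let $4<\beta'<\beta\le12$. As $H^{\beta'}$ embeds in $C^1_b$, Lemma~\ref{lem:good}(iii) and the bound $\|d\|_1\le\ell\Theta$ give $\sup_t\|\nu_t-S_t\nu_0\|_{H^{-\beta'}}\lesssim\ell\Theta$ on $\Gc$. We interpolate with~\eqref{eq:clt}, taking $\e$ small in terms of $\beta$. The stated estimate then follows from Markov's inequality. Finally, the central limit theorem in the Hilbert space $H^{-\beta}$ shows that $\zeta_N(0)$ converges in law to $\zeta_\circ$, and the map $\nu\mapsto(S_t\nu)_t$ is continuous from $H^{-\beta}$ to $C([0,T];H^{-\beta})$.\qed

\section{Landau diffusion}

Theorem~\ref{th:landau} will follow from the next statement. It says that, to leading order, the impulse can be computed along the original characteristics.

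\begin{prop}\label{prop:impulse}
We have
\[\sup_{0\le t\le T}\M\Big[P(t)-\int_0^tG^0[K]\Big]\lesssim\ell L^{\frac5{11}}\log L.\]
\end{prop}

\subsection{Logarithmic time steps}
Fix a time step $\tau\simeq L^{-10/11}$.

\begin{lem}\label{lem:tau}
We have
\[\sup_{0\le t\le T}\M\Big[P(t)-\int_0^t\big(G^{(\tau)}[K_{<r}]+G^0[K_{>r}]\big)\Big]\lesssim\ell L^{\frac5{11}}.\]
\end{lem}

\begin{proof}
We apply Proposition~\ref{prop:meso} a second time, now with $\sigma=10^{-7}$. We denote the corresponding time step by $h_1$, so that $r_0\simeq h_1^2$. We split the proof into two steps.

\medskip\noindent
{\bf Step~1:} Proof that
\begin{equation}\label{eq:R}
F_t(\bar X_i)=G_i^0[K_{>r_0}](t)+R_i(t),\qquad\sup_t\M[R(t)]\lesssim\ell.
\end{equation}
For $y\in\R^3$, let $\varphi_y(z):=\chi_0(z)K_{>r_0}(y-x)$. On $\Gc$, we have $F_t(y)=\langle\nu_t,\varphi_y\rangle+O(r_0^{-2}\ell^2\Theta^2)$. Since $\|\varphi_y\|_{H^{12}}\lesssim r_0^{-14}\lesssim N^{10^{-5}}$, estimate~\eqref{eq:clt} allows us to replace $\nu_t$ by $S_t\nu_0$. The resulting error is $O(\ell)$ in mean, uniformly in $y$. By~\eqref{eq:S},
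\[\langle S_t\nu_0,\varphi_y\rangle=K_{>r_0}\ast\bar\nu_t(y)+\langle\nu_0,g_y\rangle,\qquad g_y:=\int_0^tS_s^*\Bc_s^*(\varphi_y\circ\Phi_{t,s})\,ds.\]
At $y=\bar X_i(t)$, the first term equals $G_i^0[K_{>r_0}](t)+O(N^{-1})$. The functions $\varphi_y$ are bounded in~$L^{4/3}$ uniformly in $y$ and $r_0$. By~\eqref{eq:young}, we get $\|g_y\|_{L^2}\lesssim1$, while $\|g_y\|_{L^\infty}\lesssim r_0^{-2}$. Conditioning on $Z_i(0)$, we deduce $\E|\langle\nu_0,g_{\bar X_i(t)}\rangle|\lesssim\ell+N^{-1}r_0^{-2}$, and~\eqref{eq:R} follows.

\medskip\noindent
{\bf Step~2:} Iteration over time steps.\\
By Proposition~\ref{prop:meso} and Step~1,
\begin{equation}\label{eq:Ph1}
P(t)=\int_0^t\big(G^{(h_1)}[K_{<r}]+G^0[K_{>r}]+R\big)+\Err(t).
\end{equation}
Let $\Sigma:=\sum_{h_1\le h<\tau}\alpha(h)$, which is finite. It suffices to show that $\Sigma\lesssim\ell L^{5/11}$.

Let $h_1\le h<\tau$. To bound $\omega(h)$, we replace $G^{(h_1)}$ by $G^{(h)}$ in~\eqref{eq:Ph1}, at a total cost of at most~$\Sigma$. In each window of length $h$, we use Lemma~\ref{lem:fields}(i) for the scales $b\le\ell$ and Lemma~\ref{lem:fields}(ii) for the others. The sample fields thus contribute $O(\ell\sqrt{Lh})$ per window, so that
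\[\omega(h)\lesssim\ell\sqrt{L/h}+\Sigma+\Theta^C\ell h_1^{\frac18}h^{-1}.\]
We insert this into~\eqref{eq:alpha2} with $a:=\ell L^{1/2}h^{1/20}$. Since $h<\tau$, we have $L(h+\ell^2a^{-2})\lesssim h^{-1/10}$. Using also~\eqref{eq:param}, we obtain
\[\alpha(h)\lesssim\ell L^{\frac12}h^{\frac1{20}}+h^{\frac9{10}}\Sigma+\Theta^C\ell h_1^{\frac18}h^{-\frac1{10}}.\]
Summation over the dyadic values of $h$ gives
\[\Sigma\lesssim\ell L^{\frac12}\tau^{\frac1{20}}+\tau^{\frac9{10}}\Sigma+\Theta^C\ell h_1^{\frac1{40}}.\]
The middle term is absorbed for large $N$, and the last one is $O(\ell)$ for small $\e$. As $L^{1/2}\tau^{1/20}\simeq L^{5/11}$, the proof is complete.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:impulse}}
By Lemma~\ref{lem:tau}, it remains to compare $G^{(\tau)}[K_{<r}]$ with $G^0[K_{<r}]$. Let $b_0\simeq\ell L^4$ be a scale with $b_0\ge\ell L^4$. We split the proof into three steps.

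\medskip\noindent
{\bf Step~1:} Scales below $b_0$.\\
There are $O(\log L)$ scales between $\ell$ and $b_0$. Applying Lemma~\ref{lem:fields}(i)--(ii) in each window of length $\tau$, we find
\[\M\Big[\int_0^tG^{(\tau)}[K_{<b_0}]\Big]+\M\Big[\int_0^tG^0[K_{<b_0}]\Big]\lesssim\ell\sqrt{\tau^{-1}\log L}\lesssim\ell L^{\frac5{11}}\log L.\]

\medskip\noindent
{\bf Step~2:} Displacement between the samples.\\
Fix a window $J=[s,s+\tau]$, and set $\xi_j:=X_j^s-\bar X_j$ and $e_j:=\sup_J(|\xi_j|+|\dot\xi_j|)$. We claim that
\begin{equation}\label{eq:e}
\M[e\wedge r]\lesssim\ell L,\quad\M[(e\wedge r)\one_{e>\ell L^2}]\lesssim\ell L^{\frac5{11}},\quad\M[(e\wedge r)\one_{e>\ell N^{1/20}}]\lessapprox\ell N^{-\frac1{20}}.
\end{equation}
The labels in $\Ec_s$ contribute $O(pr)$, which is acceptable by~\eqref{eq:param}. For the other labels, \eqref{eq:restart} gives
\[e_j\lesssim|Z_j(s)-\bar Z_j(s)|\lesssim|P_j(s)|+\int_0^s|P_j|\lesssim d_j.\]
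The last bound in~\eqref{eq:e} then follows from~\eqref{eq:tail}.

By Lemmas~\ref{lem:tau} and~\ref{lem:fields}(i)--(ii), we can write $P=P'+P''$ with $\E|P_j'(t)|^2\lesssim\ell^2L/\tau\lesssim\ell^2L^2$ and $\M[P''(t)]\lesssim\ell L^{5/11}$. Here $P'$ is the integral of the sample fields at scales larger than $\ell$. Outside~$\Ec_s$, we thus have $e\le e'+e''$, where $e'$ and $e''$ satisfy the same respective bounds. The first two estimates in~\eqref{eq:e} follow, since $e\one_{e>\lambda}\le2e''+4(e')^2/\lambda$.

\medskip\noindent
{\bf Step~3:} Scales $b_0<b\le r$.\\
For $t\in J$, we estimate
\[\frac1N\sum_{j:j\ne i}\int_s^t\big(K_b(X_{ij}^s)-K_b(\bar X_{ij})\big).\]
Let $\delta_b:=(bL^{-2})\wedge(\ell N^{1/20})$ and $\Sc_b:=\{j:e_j\le\delta_b\}$. For any weights $\tilde e$, estimate~\eqref{eq:Q1} with $a=\ell$ gives
\begin{equation}\label{eq:Q4}
Q_J^b[\tilde e]\lesssim\tau\,\M[\tilde e\wedge b]+\tau\ell(\ell/b)^{\frac12}.
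\end{equation}
By~\eqref{eq:secant}, the pairs not contained in $\Sc_b$ contribute at most $CQ_J^b[e\one_{e>\delta_b}]$. A given particle matters at only a few scales:
\[\sum_{b_0<b\le r}(e\wedge b)\one_{e>\delta_b}\lesssim(\log L)(e\wedge r)\one_{e>\ell L^2}+L(e\wedge r)\one_{e>\ell N^{1/20}}.\]
Indeed, the scales $b\le e$ give a geometric sum, and only $O(\log L)$ scales satisfy $e<b<eL^2$. By~\eqref{eq:e} and~\eqref{eq:Q4}, these pairs contribute $O(\tau\ell L^{5/11}\log L)$ after summation over $b$.

For pairs in $\Sc_b$, we expand around $\bar X_{ij}$. The quadratic remainder contributes at most $CL^{-2}Q_J^b[e]\lesssim\tau\ell L^{-1}$. By Lemma~\ref{lem:cut}, the linear term contributes at most
\[C\delta_b\big(r^{\frac14}+\ell/b\big)\lesssim\ell N^{-\frac1{40}}+\ell L^{-2}\lesssim\tau\ell L^{-1}.\]
Over the $O(L)$ scales, these two terms add up to $O(\tau\ell)$. Summing over the $O(\tau^{-1})$ windows concludes the proof.\qed

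\subsection{Proof of Theorem~\ref{th:landau}}
We have $D_i(t)=\int_0^t\nabla_v\Phi_{t,s}(\bar Z_i(s))\,G_i^0[K](s)\,ds+O(N^{-1})$. By~\eqref{eq:duhamel}, an integration by parts in time and Proposition~\ref{prop:impulse},
\[\M[Z(t)-\bar Z(t)-D(t)]\lesssim\ell L^{\frac5{11}}\log L.\]
Since $\frac5{11}<0.46$, item (i) follows from Markov's inequality.

By (i) and exchangeability, it suffices to prove (ii) with $D_i$ in place of $Z_i-\bar Z_i$. By Lemma~\ref{lem:fields}(i), we may also replace $K$ by $K_{>\ell}$, at a cost $O(\ell)$ in mean. A linear combination of the components of $D_i$ at finitely many times then takes the form
\[\int_0^T\psi_i\cdot G_i^0[K_{>\ell}],\]
where $\psi_i$ is bounded, piecewise continuous in time, and depends only on $Z_i(0)$. We condition on $Z_1(0),\ldots,Z_n(0)$. The terms with $j\le n$ in $G_i^0$ are $O(N^{-1})$ in mean, and the other terms are independent and centered. We split the rest of the proof into two steps.

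\medskip\noindent
{\bf Step~1:} Proof that, for each $i\le n$, the conditional variance equals
\begin{equation}\label{eq:var}
\ell^2L\Big(\int_0^T\psi_i\cdot A(s,\bar Z_i)\psi_i\,ds+o(1)\Big).
\end{equation}
Drop the index $i$. Let $x(s)$ be the position of $\bar Z$ relative to an independent characteristic with law $f$, and set
\[I_b:=\int_0^T\psi(s)\cdot K_b(x(s))\,ds,\qquad c_{b,b'}:=\E[I_bI_{b'}].\]
Since $\sum_b\E|I_b|\lesssim1$, the variance is $\ell^2(\sum_{b,b'>\ell}c_{b,b'}+O(1))$. By Lemma~\ref{lem:occ},
\begin{equation}\label{eq:cbb}
|c_{b,2^mb}|\lesssim2^{-|m|},\qquad m\in\mathbb Z.
\end{equation}
For fixed $m$, we compute the limit of $c_{b,2^mb}$ as $b\downarrow0$. Parametrize the second characteristic by its state $(\bar X(s)-by,v_*)$ at time $s$, and let $u:=\bar V(s)-v_*$. Then
\[c_{b,2^mb}=\int_0^T\iint f_s(\bar X(s)-by,v_*)\,\big(\psi(s)\cdot K_1(y)\big)\,\big(bI_{2^mb}\big)\,dy\,dv_*\,ds.\]
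By~\eqref{eq:occ}, we have $|bI_{2^mb}|\le C_m|u|^{-1}$, so dominated convergence applies. The assumption $T^2\|\nabla E\|_{L^\infty}\le\frac12$ gives $|x(t)|\ge\frac12|t-s||u|-Cb$ for all $t\in[0,T]$. For $u\ne0$, only times $t=s+b\theta$ with bounded $\theta$ therefore contribute to $I_{2^mb}$, and $b^{-1}x(s+b\theta)\to y+\theta u$. Hence, for almost every $s$,
\[bI_{2^mb}\to\int_\R\psi(s)\cdot K_{2^m}(y+\theta u)\,d\theta.\]
We now sum these limits over $m$. With $y_\perp:=\Pi(u)y$, we have
\[\int_\R K(y+\theta u)\,d\theta=\pm\frac{2y_\perp}{|u||y_\perp|^2},\qquad\int_\R|K(y+\theta u)|\,d\theta\lesssim\frac1{|u||y_\perp|}.\]
The second bound justifies summing under the integral. Viewing $\chi$ as a function of the radius, we have $\int_0^\infty(\chi(\varrho)-\chi(2\varrho))\frac{d\varrho}\varrho=\log2$. In spherical coordinates, this gives
\[\pm\int_{\R^3}K_1(y)\otimes\frac{2y_\perp}{|u||y_\perp|^2}\,dy=\frac{2\log2}{|u|}\int_{\mathbb S^2}\frac{y\otimes y_\perp}{|y_\perp|^2}\,dS(y)=4\pi\log2\,\frac{\Pi(u)}{|u|}.\]
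In view of~\eqref{eq:A}, we have shown that
\[\sum_{m\in\mathbb Z}\lim_{b\downarrow0}c_{b,2^mb}=2\log2\int_0^T\psi\cdot A(s,\bar Z)\psi\,ds.\]
The number of scales $b>\ell$ that contribute is $\frac L{2\log2}+O(1)$. By~\eqref{eq:cbb} and Ces\`aro summation, we obtain~\eqref{eq:var}.

\medskip\noindent
{\bf Step~2:} Conclusion.\\
By Lemma~\ref{lem:occ}, we have $(\E|I_b|^3)^{1/3}\lesssim b^{-1/3}$, so that $\E|\sum_{b>\ell}I_b|^3\lesssim\ell^{-1}$. The third moments of the independent terms therefore add up to $O(N^{-2}\ell^{-1})=O(\ell^3)$. This is $o((\ell^2L)^{3/2})$, which is Lyapunov's condition.

For distinct $i,i'\le n$, the conditional covariance is $O(\ell^2)$ in absolute mean. Indeed, once a third characteristic $\bar Z_j$ is fixed, the integrals $\int_0^T|K(\bar X_{ij})|$ and $\int_0^T|K(\bar X_{i'j})|$ are independent and have bounded means.

Lyapunov's central limit theorem now applies conditionally. After division by $\ell\sqrt L$, the processes $D_1,\ldots,D_n$ converge in finite-dimensional distributions, jointly with $\bar Z_1,\ldots,\bar Z_n$, to
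\[\int_0^t\nabla_v\Phi_{t,s}(\bar Z_i(s))\,A(s,\bar Z_i(s))^{1/2}\,dB_i(s),\qquad1\le i\le n,\]
where the Brownian motions $B_i$ are independent. These are the solutions of~\eqref{eq:SDE}.

Finally, the case $n=2$ and exchangeability show that the empirical distribution of the variables $|D_i(t)|/(\ell\sqrt L)$ converges in probability to the law of $|\Xi(t)|$. With $K$ replaced by~$K_{>\ell}$, these variables are bounded in $L^2$ by Lemma~\ref{lem:fields}(ii). Their empirical mean therefore converges in probability to $\E|\Xi(t)|$.\qed

\end{document}
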